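# Meromorphic Parahoric Higgs Torsors and Langlands Duality on Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a complex simple group and $G^\vee$ its Langlands dual. We prove that wild Hitchin spaces of $G$ and $G^\vee$ have equivalent derived categories of coherent sheaves. The curve and the irregular types are arbitrary, ramified types included, and the residues are generic. The equivalence holds over the whole Hitchin base and on every Hitchin fibre. This is the classical limit of the geometric Langlands correspondence with wild ramification, for generic residues. We first construct a Poincaré line bundle from local symbols, which also determines the dual level structure at a ramified pole. We then extend it to a maximal Cohen–Macaulay sheaf, using the geometric Satake equivalence and a local Lefschetz argument along galleries in the affine building.

## 1. Introduction

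### 1.1. Background

The wild nonabelian Hodge correspondence relates meromorphic Higgs bundles, irregular connections and Stokes local systems. For vector bundles it is due to Sabbah and Biquard–Boalch [BB]. Huang–Sun [HS] treat a reductive group $G$ and unramified irregular types, using meromorphic parahoric ("merohoric") Higgs torsors. Some ramified examples are studied in [BBMY].

A principal reason for allowing a general group is Langlands duality. Witten [Wi] proposed that the geometric Langlands correspondence with wild ramification comes from mirror symmetry between wild Hitchin spaces of $G$ and $G^\vee$. Its classical limit, in the sense of Donagi–Pantev [DP], should be a Fourier–Mukai equivalence over the Hitchin base.

For the usual Hitchin system, the smooth fibres are dual by [HT, DP, CZ]. The difficulty is in the singular fibres. Arinkin [Ar] treated integral spectral curves for $\mathrm{GL}_n$, using Haiman's work on Hilbert schemes of points. His theorem was extended within type A in [MRV, FHR, To], and to Prym varieties of étale double covers in [Yu]. For general $G$, Li [Li] constructed a Poincaré line bundle for singular cameral curves and obtained a partial duality, and a local duality is studied in [Loc]. A general conjecture without poles is formulated in [PT].

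| Structure group | Smooth fibres | Equivalence including singular fibres |
|---|---|---|
| Type A | [HT] | [Ar], [MRV], [FHR], [To] |
| Simple $G$ | [DP], [CZ] | this paper, for wild Hitchin spaces |

Ramified poles raise a further problem, already on smooth fibres. The centralizer of the Higgs field at such a pole is a nonsplit torus, and one has to find which of its integral models are dual.

### 1.2. Main Result

Let $G$ be a connected complex algebraic group with simple Lie algebra, maximal torus $T$ and Weyl group $W$. Let $\chi:\mathfrak g\to\mathfrak c=\mathfrak t/W$ be the characteristic map. The Killing form $(\,,)$ gives an isomorphism $\iota:\mathfrak t\to\mathfrak t^\vee$, which identifies the spaces $\mathfrak c$ for $G$ and $G^\vee$.

Let $X$ be a smooth connected projective curve and $D\subset X$ a nonempty finite set. At $x\in D$ choose a local coordinate $z=t^m$, put $\zeta=e^{2\pi i/m}$, and fix:

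- an element $w_x\in W$ with $w_x^m=1$;
- an *irregular type* $Q_x\in t^{-1}\mathfrak t[t^{-1}]$ with $Q_x(\zeta t)=w_xQ_x(t)$;
- a *residue* $\Lambda_x\in\mathfrak t^{w_x}$;
- a *level*, that is, a finite subgroup $\Gamma_x\subset X_*(T)/(1-w_x)X_*(T)$.

We call the residues *generic* if both of the following hold.

**(G1)** No root vanishes on both $Q_x$ and $\Lambda_x$.

**(G2)** We have $\sum_x(\xi_x,\Lambda_x)\ne0$ whenever the elements $\xi_x\in\mathfrak t^{w_x}$ all lie in the $W$-orbit of one fundamental coweight.

These conditions do not restrict the irregular types. Suppose only that $Q_x(\zeta t)\in WQ_x(t)$. Choose $w_x$ to preserve a positive system of the roots vanishing on $Q_x$, and enlarge $m$ if necessary. Then (G1) and (G2) hold outside finitely many hyperplanes. Condition (G2) is vacuous if some $w_x$ has no nonzero fixed vector.

Let $M$ be the stack of meromorphic $G$-Higgs bundles with formal types $dQ_x+\Lambda_x\,dz/z$ and levels $\Gamma_x$ (Definition 2.3). Let $M^\vee$ be the stack for the dual data below, where $\Gamma_x^\perp$ is defined in §2.1.

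| | $M$ | $M^\vee$ |
|---|---|---|
| group | $G$ | $G^\vee$ |
| irregular types | $Q_x$ | $\iota Q_x$ |
| residues | $\Lambda_x$ | $\iota\Lambda_x$ |
| levels | $\Gamma_x$ | $\Gamma_x^\perp$ |

The two stacks have the same Hitchin base $\mathcal A$.

**Theorem** (Theorems 3.3 and 4.3). *Assume that the residues are generic. There is a maximal Cohen–Macaulay sheaf $\mathcal K$ of rank one on $M\times_{\mathcal A}M^\vee$, flat over both factors, whose integral transform is an equivalence*
$$D^b\mathrm{Coh}(M)\xrightarrow{\ \sim\ }D^b\mathrm{Coh}(M^\vee).$$
*It takes the structure sheaf of the Kostant section to $\mathcal O_{M^\vee}$. For every $a\in\mathcal A$ it induces an equivalence $D^b\mathrm{Coh}(M_a)\simeq D^b\mathrm{Coh}(M_a^\vee)$.*

### 1.3. Further Remarks

First, merohoric Higgs torsors correspond to a particular choice of levels (Remark 2.4). In the unramified case $w_x=1$, all levels are trivial and both sides parametrize objects of the kind considered in [HS]. In the ramified case, the dual of the parahoric level need not be parahoric. For example, take $G=E_8$, $X=\mathbb P^1$ and one pole, with $w=-1$ and $Q=z^{-k/2}\gamma$, where $\gamma$ is regular and $k\geq3$ is odd. The parahoric level is $(\mathbb Z/2)^8$ and its dual is $0$. So the mirror is an étale cover of degree $256$ of the original stack.

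Second, we indicate the origins of the method. The passage from a flat kernel to an equivalence in §4 follows Arinkin's strategy [Ar]. The construction of the kernel in §3.3 is different and uses no Hilbert schemes. It combines reflection functors of the kind used in [BM], the description of equivariant cohomology under geometric Satake [Gi, YZ], and a local Lefschetz lemma in the style of Grothendieck and Kollár [Ko]. Connecting points of an affine Springer fibre by chains of lines goes back to [KL], and Hecke modifications are used to reach regular Higgs fields in [FR].

Finally, we do not treat nongeneric residues, where stability conditions enter, or the de Rham form of the correspondence.

## 2. Preliminaries

We abbreviate maximal Cohen–Macaulay to MCM. Local properties of sheaves on stacks are checked on smooth charts. On a Gorenstein scheme, MCM sheaves are reflexive. Reflexive sheaves, and maps between them, extend uniquely across closed subsets of codimension at least two.

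### 2.1. Local Part

Put $K=\mathbb C(\!(z)\!)$ and $O=\mathbb C[\![z]\!]$. For $w\in W$ with $w^m=1$, let $T_w$ be the $K$-torus with
$$T_w(K)=\{g\in T(\mathbb C(\!(t)\!)):g(\zeta t)=w(g(t))\}.$$
Embed it in $G_K$ as a maximal torus. Its Lie algebra has lattices $\mathfrak t_{w,>0}\subset\mathfrak t_{w,\ge0}$, defined by the order in $t$. An element $g\in T_w(K)$ is *bounded* if it lies in $T(\mathbb C[\![t]\!])$. The map $g\mapsto g(0)$ sends the bounded elements onto $T^w$.

Over $K$, and over $\mathbb C(X)$, torsors under tori are trivial and the norm from a splitting field is surjective. The Kottwitz homomorphism [Kot, §7] is
$$k:T_w(K)\twoheadrightarrow X_w:=X_*(T)/(1-w)X_*(T),\qquad k(\mathrm{Nm}\,g')=\operatorname{ord}g'.$$
The bounded subgroup is the preimage of the torsion, and its neutral component is $\ker k$. Note that $X_w$ is the character group of $(T^\vee)^w$.

Let $g'\in T(\mathbb C(\!(t)\!))$ and $f'\in T^\vee(\mathbb C(\!(t)\!))$ have orders $\lambda$ and $\mu$. Their tame symbol is
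$$\{g',f'\}=(-1)^{\langle\lambda,\mu\rangle}\bigl(\mu(g')/\lambda(f')\bigr)(0).$$
It is Galois invariant. Hence
$$(\mathrm{Nm}\,g',\mathrm{Nm}\,f'):=\{g',\mathrm{Nm}\,f'\}=\{\mathrm{Nm}\,g',f'\}$$
is a well-defined pairing $T_w(K)\times T_w^\vee(K)\to\mathbb C^*$. It satisfies
$$(g,f)=k(g)(f(0))^{-1}\ \text{ for bounded }f,\qquad (g,f)=k(f)(g(0))\ \text{ for bounded }g.\tag{2.1}$$

For a finite subgroup $\Gamma\subset X_w$, put $J(\Gamma)=k^{-1}(\Gamma)$. Define the dual level $\Gamma^\perp$ by
$$J(\Gamma^\perp)=\{f\in T_w^\vee(K)\text{ bounded}:\lambda(f(0))=1\text{ for all }\lambda\in\Gamma\}.$$

Away from the poles we use regular centralizers. A generically regular semisimple $a\in\mathfrak c(O)$ lifts to $h(t)\in\mathfrak t[\![t]\!]$ with $h(\zeta t)=wh(t)$, for some $m$ and $w$. The regular centralizers $J_a$ and $J_a^\vee$ have generic fibres $T_w$ and $T_w^\vee$. Let $\delta(a)$ be the colength of $\operatorname{Lie}J_a$ in $\mathfrak t_{w,\ge0}$. It is the same for $G$ and $G^\vee$, and equals the dimension of the affine Springer fibre [Ng, §3].

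**Lemma 2.1.**

1. *The groups $J(\Gamma)$ and $J(\Gamma^\perp)$ are the annihilators of each other.*
2. *The groups $J_a(O)$ and $J^\vee_a(O)$ are orthogonal. If $\delta(a)=0$, they are the annihilators of each other.*

*Proof.* (1) By (2.1), the annihilator of $J(\Gamma^\perp)$ is $J(\Gamma)$. If $f$ annihilates $J(\Gamma)\supset\ker k$, then $k(f)$ is torsion. So $f$ is bounded, and it lies in $J(\Gamma^\perp)$ by (2.1).

(2) Let $G_0$ be the Levi subgroup centralizing $h(0)$. Let $\gamma\in\mathfrak g_0(O)$ be the Kostant representative, for $G_0$, of $h(t)$. Its reduction is regular in $\mathfrak g$. Identifying $T_w$ with the centralizer of $\gamma$, we get $J_a(O)=T_w(K)\cap G_0(O)$.

The special fibre of $J_a^\vee$ is the product of $Z(G_0^\vee)$ and a unipotent group. Thus $f\mapsto f(0)$ maps $J_a^\vee(O)$ onto $Z(G_0^\vee)=\operatorname{Hom}(\pi_1G_0,\mathbb C^*)$. By (2.1), an element $g$ annihilates $J_a^\vee(O)$ exactly when it lies in the neutral component of $G_0(K)$. This proves orthogonality.

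Now $\gamma-h(0)$ is topologically nilpotent. So the affine Springer fibre of $\gamma$ meets each component of $\mathrm{Gr}_{G_0}$ in a connected set [KL, §2]. If $\delta(a)=0$, this set is a point. Then any such $g$ fixes the base point, so $g\in G_0(O)$. ∎

### 2.2. Global Part

Let $L=K_X(\sum_{x\in D}N_xx)$, with all $N_x$ large and even. Let $\mathcal A_L$ be the generically regular semisimple part of the $L$-twisted Hitchin base. Let $M_L\to\mathcal A_L$ be the stack of $L$-twisted $G$-Higgs bundles, and $J_L$ the regular centralizer on $X\times\mathcal A_L$.

A Higgs bundle is *regular* if its field is regular at every point. A point of $\mathcal A_L$ is *elliptic* if the monodromy of its cameral cover fixes no nonzero vector in $\mathfrak t$. We use the following standard facts, in their form over $\mathbb C$.

**Theorem 2.2** ([Ng, §§4.3, 4.7, 4.14, 4.16, 6.1]). *The stack $M_L$ is smooth, and flat over $\mathcal A_L$ with reduced fibres. Its regular locus is dense in every fibre, and is the whole fibre over a dense open set. The Kostant section identifies this locus with the stack of $J_L$-torsors. Over the elliptic locus, $M_L$ is Deligne–Mumford and proper.*

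Write $dQ_x+\Lambda_x\,dz/z=u_x^0\,dz/z$.

**Definition 2.3.** Let $\mathfrak F$ classify $G$-Higgs bundles $(E,\varphi)$ on $X\setminus D$ with a trivialization on the formal punctured disc at each $x\in D$, in which
$$\varphi=u_x\,dz/z,\qquad u_x\in u_x^0+\mathfrak t_{w_x,>0}.\tag{2.2}$$
The *wild Hitchin space* is $M=\mathfrak F/\prod_xJ(\Gamma_x)$. The *Hitchin base* $\mathcal A$ classifies characteristics $a$ on $X\setminus D$ together with elements $u_x$ as in (2.2) satisfying $\chi(u_x\,dz/z)=a$. The Hitchin map is denoted by $\mathsf h:M\to\mathcal A$.

By (G1), $a$ determines $u_x$, and the Jacobian of $\chi$ has constant valuation on $u^0_x+\mathfrak t_{w_x,>0}$. Hensel's lemma then presents $\mathcal A$ as a closed subscheme of the space of characteristics $a$ and sufficiently long jets of the $u_x$. In particular, $\mathcal A$ has finite type and maps to $\mathcal A_L$.

**Remark 2.4.** Let $\theta_x$ be a point of the building of $T_{w_x}$ inside that of $G$. By [HR], the parahoric subgroup $G_{\theta_x}(K)$ meets $T_{w_x}(K)$ in $J(\Gamma_x)$, where $\Gamma_x=\ker\bigl((X_{w_x})_{\rm tors}\to\pi_1G\bigr)$. For these levels, $M$ is the stack of merohoric $\mathcal G_{\boldsymbol\theta}$-Higgs torsors whose field is $G_{\theta_x}(K)$-conjugate to the form (2.2).

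From now on the residues are generic. Let $J$ be the group scheme on $X\times\mathcal A$ which is $J_L$ away from $D$ and has $O$-points $J(\Gamma_x)$ at $x\in D$. The Picard stack $P$ of $J$-torsors acts on $M$. Let $M^{\rm reg}$ be the locus where $\varphi$ is regular on $X\setminus D$. Let $\delta_a$ be the sum of the local invariants $\delta$ over $X\setminus D$.

**Proposition 2.5.**

1. *The base $\mathcal A$ is smooth of some pure dimension $n$, and $M$ is a smooth Deligne–Mumford stack of dimension $2n$. The map $\mathsf h$ is proper and flat with reduced Gorenstein fibres.*
2. *The locus $M^{\rm reg}$ is dense in every fibre. A Kostant section $\kappa$ identifies it with $P$.*
3. *The set $\{a:\delta_a\ge\delta\}$ has dimension at most $n-\delta$.*

*Proof.* **Step 1: ellipticity.** Suppose that the monodromy of $a\in\mathcal A$ fixes a nonzero vector. Then it lies in a maximal parabolic subgroup of $W$, so it fixes a conjugate $\xi$ of a fundamental coweight. Pairing $\xi$ with the tautological $\mathfrak t$-valued form on the cameral cover gives a meromorphic form on $X$, holomorphic outside $D$. Its residues are numbers $(\xi_x,\Lambda_x)$ as in (G2). This contradicts the residue theorem, so every $a\in\mathcal A$ is elliptic.

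**Step 2: comparison with $M_L$.** Let $R$ be the coordinate ring of the affine space $u_x^0+\mathfrak t_{w_x,>0}$. By (G1), every root is invertible in $R(\!(t)\!)$ on the universal element $u$. So $u$ is conjugate over $R(\!(t)\!)$ to the Kostant representative of $\chi(u)$. The obstruction to conjugating over $R(\!(z)\!)$ lies in $H^1(\mu_m,T(R(\!(t)\!)))$. Since $1+tR[\![t]\!]$ is uniquely divisible, this group is the same as for $R=\mathbb C$, hence zero. Fix such a conjugation.

Let $\widehat M$ classify points of $M_L\times_{\mathcal A_L}\mathcal A$ together with an isomorphism to the Kostant Higgs bundle at the points of $D$. It is smooth and of finite type over $M_L\times_{\mathcal A_L}\mathcal A$. Let $\widehat J\subset J_L$ consist of the sections equal to $1$ on $D$. By formal gluing,
$$\widehat M=\mathfrak F\big/\textstyle\prod_x\widehat J(O_x).$$
The group $\widehat J(O_x)$ is the exponential of a lattice of constant colength in $\mathfrak t_{w_x,>0}$. Thus $M$ is the quotient of $\widehat M$ by the smooth affine group scheme $\prod_xJ(\Gamma_x)/\widehat J(O_x)$. We obtain smooth maps
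$$M\twoheadleftarrow\widehat M\longrightarrow M_L\times_{\mathcal A_L}\mathcal A.\tag{2.3}$$
Theorem 2.2 now gives (2). It also shows that $\mathsf h$ is flat and of finite type, with reduced Gorenstein fibres.

**Step 3: properness.** Passing to trivial levels replaces $M$ by a finite étale cover, so assume $\Gamma_x=0$. The connected bounded commutative group $J(0)$ lies in an Iwahori subgroup. After conjugation it lies in $G(O)$, which gives a map $M\to M_L\times_{\mathcal A_L}\mathcal A$. It suffices to check the valuative criterion for this map over $R=\mathbb k[\![s]\!]$, with $\mathbb k$ algebraically closed.

The ring $R(\!(t)\!)$ is principal, so $H^1(R(\!(z)\!),T_{w_x})=0$ as in Step 2. Hence there is a trivialization $\psi$ over $R(\!(z)\!)$ satisfying (2.2). Multiplying it by an element of $T_{w_x}(K)$, we may assume that it gives the prescribed level structure at the geometric generic point. The position of $\psi$ relative to the given bundle on $R[\![z]\!]$ is a point of $\mathrm{Gr}_G(R)$ which is generically the base point. It is therefore the base point, and $\psi$ gives the required extension. The extension is unique because $J(0)$ is closed in $G(O)$.

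**Step 4: smoothness.** Deformations of a point of $M_a$ are controlled by a complex $\mathcal C=[\mathcal C^0\to\mathcal C^1]$. Away from $D$ it is $\operatorname{ad}\varphi:\operatorname{ad}E\to\operatorname{ad}E\otimes K_X$. At $x\in D$ it is the sum of an acyclic complex and
$$\mathfrak t_{w_x,\ge0}\xrightarrow{\ 0\ }\mathfrak t_{w_x,>0}\,dz/z.$$
These two lattices are dual under the residue pairing. So if $\mathfrak z$ is the kernel of the differential of $\mathcal C$, its cokernel modulo torsion is $\mathfrak z^*\otimes K_X$.

A global section of $\mathfrak z$ has constant characteristic, and so gives a monodromy invariant vector in $\mathfrak t$. By Step 1, $H^0(\mathfrak z)=0$. Serre duality gives $\mathbb H^2(\mathcal C)=0$. Hence $M$ is smooth and Deligne–Mumford.

Deformations of $a$ are controlled by $(\operatorname{Lie}J_a)^*\otimes K_X$. Away from $D$, this is Kostant's identification of the Lie algebra of the regular centralizer with $T^*\mathfrak c$. At $D$ it is the duality of lattices above. Since $\operatorname{Lie}J_a\subset\mathfrak z$ has no sections, $\mathcal A$ is smooth of dimension $n=h^1(\operatorname{Lie}J_a)=\dim P_a$. This number is constant by Riemann–Roch.

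**Step 5: proof of (3).** The infinitesimal action of $P_a$ factors as
$$H^1(\operatorname{Lie}J_a)\twoheadrightarrow H^1(\mathfrak z)\hookrightarrow\mathbb H^1(\mathcal C).$$
So the orbit has dimension $h^1(\mathfrak z)$. The differential $d\mathsf h$ factors through $H^0(\mathfrak z^*\otimes K_X)$, and hence has rank at most $h^1(\mathfrak z)$.

The local modifications by neutral components of bounded subgroups generate a connected affine subgroup of dimension $\delta_a$ in the coarse group of $P_a$. This subgroup has a fixed point in the proper coarse space of $M_a$. At that point $\operatorname{rank}d\mathsf h\le n-\delta_a$. Sard's theorem gives (3). This is Ngô's argument for integrable systems. ∎

If $\delta_a=0$, then $P_a$ is proper and $M_a=M_a^{\rm reg}$. So $M\setminus M^{\rm reg}$ has codimension at least two. It follows that $\omega_M$ is pulled back from $\mathcal A$, since this holds on the group stack $P$.

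## 3. Poincaré Sheaves

From now on we write $Y=M^\vee$.

### 3.1. Symbols and Regular Loci

The following construction applies to $(J,J^\vee)$ and $(\widehat J,\widehat J^\vee)$ over $\mathcal A$, and to $(J_L,J_L^\vee)$ over $\mathcal A_L$.

Let $X_a^\circ$ be the complement of the discriminant, and also of $D$ in the first two cases. Let $\widetilde X_a^\circ\to X_a^\circ$ be the cameral $W$-cover. A rational section $s$ of a $J_a$-torsor is *admissible* if it is regular at all points outside $X_a^\circ$. Its divisor is a sum $\sum\lambda_i\tilde p_i$, with $\lambda_i\in X_*(T)$ and $\tilde p_i\in\widetilde X_a^\circ$, where each term is taken modulo $W$. For a rational section $f$ of $J_a^\vee$, put $f(\sum\lambda_i\tilde p_i)=\prod\lambda_i(f(\tilde p_i))$.

Tori over $\mathbb C(X)$ satisfy weak approximation, because the local norm maps are surjective. So every torsor has an admissible section whose divisor avoids a given finite set. Letting the $\tilde p_i$ vary gives a map to the stack of torsors. It becomes smooth at the given point after adding enough cancelling pairs $\lambda\tilde p-\lambda\tilde p$ and varying their points separately. Indeed, classes of simple poles at general points span $H^1(\operatorname{Lie}J_a)$. We call these *divisor charts*.

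As for Deligne's pairing [De], we define a line bundle $\mathcal P$ on the product of the two stacks of torsors over the base. It is generated by symbols $\langle s,s^\vee\rangle$, for admissible sections with disjoint divisors, subject to
$$\langle gs,s^\vee\rangle=g(\operatorname{div}s^\vee)\langle s,s^\vee\rangle,\qquad\langle s,fs^\vee\rangle=f(\operatorname{div}s)\langle s,s^\vee\rangle.\tag{3.1}$$
The consistency condition is $g(\operatorname{div}f)=f(\operatorname{div}g)$. Overlaps of divisor charts are smooth, so we may check it at closed points. There, Weil reciprocity on the cameral curve gives $\prod_{c\in X}(g,f)_c=1$. The factors with $c\notin X_a^\circ$ are trivial by Lemma 2.1, and the remaining factors give the condition. The bundle $\mathcal P$ is multiplicative in each variable.

**Proposition 3.1.** *Let $a\in\mathcal A$ have $\delta_a=0$. Then $\mathcal P$ identifies $P_a$ with the stack of multiplicative line bundles on $P_a^\vee$, and conversely. Hence it gives an equivalence $D^b\mathrm{Coh}(M_a)\simeq D^b\mathrm{Coh}(Y_a)$.*

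*Proof.* Let $v\in P_a$ have an admissible section $s$ with divisor $E$. Suppose we are given a multiplicative trivialization of $\mathcal P(v,\cdot)$.

For a divisor $E^\vee$ disjoint from $E$, with canonical section $s^\vee$, the trivialization sends $\langle s,s^\vee\rangle$ to a number. This number is multiplicative in $E^\vee$ and algebraic in its points. So it equals $g(E^\vee)$ for a unique section $g$ of $J_a$ on $X_a^\circ\setminus|E|$.

Put $\Sigma=|E|\cup(X\setminus X_a^\circ)$. For $f$ regular at $\Sigma$, (3.1) gives $g(\operatorname{div}f)=f(E)$. By reciprocity,
$$f(E)\prod_{c\in\Sigma}(g,f)_c=1.$$
Weak approximation separates the points of $\Sigma$. At $|E|$ we find $\operatorname{div}g=E$. At the other points, $g$ annihilates $J_a^\vee(O_c)$, so $g\in J_a(O_c)$ by Lemma 2.1. Thus $g^{-1}s$ is the unique global section of $v$ inducing the given trivialization.

This shows that the map from $P_a$ to the dual of $P^\vee_a$ is fully faithful. The same holds with the groups exchanged. Both stacks are proper of dimension $n$, and duality exchanges automorphism groups with component groups. Counting components shows that both maps are equivalences. The last assertion is Mukai's theorem for such Picard stacks [CZ, Appendix A]. ∎

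### 3.2. Statement of Results

The Kostant sections let us regard $\mathcal P$ as a line bundle on $M^{\rm reg}\times_{\mathcal A}Y^{\rm reg}$. The complement of this locus in the Gorenstein stack $M\times_{\mathcal A}Y$ has codimension at least two. The *Poincaré sheaf* $\mathcal K$ is the reflexive extension of $\mathcal P$. Define $\mathcal K_L$ on $M_L\times_{\mathcal A_L}M_L^\vee$ in the same way.

The stacks $M\times_{\mathcal A}Y^{\rm reg}$ and $M^{\rm reg}\times_{\mathcal A}Y$ are smooth, so $\mathcal K$ is a line bundle on them. Any $x\in M_a$ differs from $\kappa(a)$ over $X_a^\circ$ by a $J_a$-torsor, and thus defines a $T$-bundle $\mathcal T_x$ on $\widetilde X_a^\circ$. From (3.1) and uniqueness of reflexive extensions, we get isomorphisms in families
$$\mathcal K\bigl(x,\textstyle\sum\mu_j\tilde z_j\bigr)\cong\bigotimes_j\mu_j(\mathcal T_x|_{\tilde z_j}),\tag{3.2}$$
$$\mathcal K(x,v+y)\cong\mathcal K(x,v)\otimes\mathcal K(x,y)\qquad(v\in P^\vee).\tag{3.3}$$
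The same statements hold with the groups exchanged, and for $\mathcal K_L$.

**Proposition 3.2.** *The sheaf $\mathcal K_L$ is MCM.*

We prove this in §3.3.

**Theorem 3.3.** *The sheaf $\mathcal K$ is MCM, and flat over $M$ and over $Y$.*

*Proof.* An MCM sheaf on a stack that is flat over a smooth base is itself flat over that base. So $\mathcal K_L$ is flat over $\mathcal A_L$ with MCM fibres. By (2.3) and the smoothness of $\mathcal A$, its pullback to $\widehat M\times_{\mathcal A}\widehat Y$ is MCM.

On the product of the regular loci, this pullback and the pullback of $\mathcal K$ are both the line bundle $\mathcal P$ for $(\widehat J,\widehat J^\vee)$. They therefore agree everywhere. Since $\widehat M\times_{\mathcal A}\widehat Y$ is a smooth cover of $M\times_{\mathcal A}Y$, the sheaf $\mathcal K$ is MCM. Flatness follows because $M$ and $Y$ are smooth. ∎

### 3.3. Local Study

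In this subsection only, $M$, $Y$ and $\mathcal K$ stand for $M_L$, $M_L^\vee$ and $\mathcal K_L$. We begin with commutative algebra.

**Lemma 3.4.** *Let $\mathcal N$ be a reflexive sheaf on a Gorenstein scheme of finite type over $\mathbb C$. Let $H$ be cut out by a regular sequence, and let $\Sigma\subset H$ be closed of codimension at least three. Suppose that $\mathcal N$ is MCM at the points of $H\setminus\Sigma$, and that $\mathcal N|_{H\setminus\Sigma}$ extends to an MCM sheaf on $H$. Then $\mathcal N$ is MCM along $H$.*

*Proof.* Work near a point of $H=V(f_1,\dots,f_l)$, and put $H_k=V(f_1,\dots,f_k)$. The non-MCM locus of $\mathcal N$ meets each $H_k$ in codimension at least three. Let $\mathcal N_k$ be the reflexive hull of $\mathcal N|_{H_k}$. By assumption $\mathcal N_l$ is MCM. We use descending induction on $k$.

Put $N=\mathcal N_k$ and $f=f_{k+1}$. The map $N/fN\to\mathcal N_{k+1}$ is injective, and its cokernel $C$ is supported in codimension at least three in $H_{k+1}$. If $C\ne0$, localize at a generic point $\mathfrak m$ of its support. Then $H^1_{\mathfrak m}(N/fN)=C$ and $H^2_{\mathfrak m}(N/fN)=0$. This gives an exact sequence
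$$0\to C\to H^2_{\mathfrak m}(N)\xrightarrow{\ f\ }H^2_{\mathfrak m}(N)\to0.$$
Since $N$ is $S_2$ of dimension at least four, local duality shows that $H^2_{\mathfrak m}(N)$ has finite length. By Nakayama's lemma it vanishes, a contradiction. So $N/fN=\mathcal N_{k+1}$, and $N$ is MCM. ∎

Fix $p\in X$ and trivialize a square root of $L$ near $p$. Let $I\subset G(O_p)$ be the standard Iwahori subgroup. Let $\mathbf P_0,\dots,\mathbf P_r$ be the minimal parahoric subgroups strictly containing it, and let $s_0,\dots,s_r$ be the corresponding linear reflections of $\mathfrak t$.

For a parahoric $\mathbf P$, let $M_{\mathbf P}$ be the stack over $\mathcal A_L$ of torsors with level $\mathbf P$ at $p$ and Higgs field in $\operatorname{Lie}\mathbf P$ there. Write $M_i=M_{\mathbf P_i}$. Let $\overline{\mathbf P}$ be the reductive quotient of $\mathbf P$, with Lie algebra $\mathfrak l$.

**Lemma 3.5.** *Evaluation $\mathrm{ev}:M_{\mathbf P}\to[\mathfrak l/\overline{\mathbf P}]$ is smooth.*

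*Proof.* The relative deformation complex is $\operatorname{ad}^+\to\operatorname{ad}^+\otimes L$, where $\operatorname{ad}^+\subset\operatorname{ad}$ is given at $p$ by the pronilpotent radical. The dual of $\operatorname{ad}^+$ is $\operatorname{ad}(p)$. So the obstruction space is dual to the space of sections of $\operatorname{ad}(p)\otimes K_X\otimes L^{-1}$ commuting with $\varphi$. Such a section is nilpotent, because $K_X(p)\otimes L^{-1}$ has negative degree. It is also generically semisimple, hence zero. ∎

The maps $q:M_I\to M$ and $\pi_i:M_I\to M_i$ are base changes, along $\mathrm{ev}$, of Grothendieck–Springer maps. We also have a smooth map $\varepsilon:M_I\to\mathfrak t$.

For any of these stacks $N$, write $N_Y=N\times_{\mathcal A_L}Y$. It is Gorenstein. The open part $N_Y^\circ$ where $y$ is regular is dense in each fibre over $N$, and is the whole fibre over a dense open subset of $N$. So its complement has codimension at least two.

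**Lemma 3.6.** *Let $\pi:M_I\to N$ be $q$ or $\pi_i$, and let $F$ be a vector bundle on $N_Y^\circ$. If the reflexive extension of $\pi^*F$ is MCM at $(x,y)$, then the reflexive extension of $F$ is MCM at $(\pi x,y)$.*

*Proof.* Call the two extensions $\widetilde{\mathcal N}$ and $\mathcal N$. In a smooth chart, lift $\mathrm{ev}$ to a smooth map to $\mathfrak l$. The point $x$ specifies a Borel subalgebra $\mathfrak b\subset\mathfrak l$. Put $H=\mathrm{ev}^{-1}(\mathfrak b)\subset N_Y$.

This is also the fibre over $\mathfrak b$ of the flat map from $(M_I)_Y$ to the flag variety of $\mathfrak l$. So $H$ is cut out by a regular sequence in both spaces. In particular, $\widetilde{\mathcal N}|_H$ is MCM after shrinking.

Let $\Sigma\subset H$ be the locus where both $\mathrm{ev}$ and $y$ are nonregular. The nonregular elements have codimension at least two in $\mathfrak b$, so $\Sigma$ has codimension at least three in $H$.

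Where $y$ is regular, $\mathcal N$ is locally free. Where $\mathrm{ev}$ is regular, $\pi$ is finite and flat. In both cases $\widetilde{\mathcal N}=\pi^*\mathcal N$. Hence $\mathcal N$ is MCM along $H\setminus\Sigma$, and restricts there to $\widetilde{\mathcal N}|_H$. Apply Lemma 3.4. ∎

For words $b$ in the letters $0,\dots,r$, define sheaves on $(M_I)^\circ_Y$ by
$$F_\emptyset=q^*\mathcal K,\qquad F_{ib}=\pi_i^*\pi_{i*}F_b.$$
Put $R=\mathcal O(\mathfrak t)$, and define free $R$-modules $S_\emptyset=R$ and $S_{ib}=R\otimes_{R^{s_i}}S_b$.

Take a divisor chart for $y$ whose points avoid $p$. By (3.2), $F_\emptyset$ is then a line bundle that depends only on the Higgs bundle away from $p$. So it is pulled back from every $M_i$. Since $\pi_{i*}\mathcal O=\mathcal O\otimes_{R^{s_i}}R$, the chart gives an isomorphism
$$F_b\cong F_\emptyset\otimes\varepsilon^*S_b.\tag{3.4}$$
Thus $F_b$ and $\pi_{i*}F_b$ are vector bundles. Let $\mathcal K_b$ be the reflexive extension of $F_b$.

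Call $x\in M$ *good* if $\mathcal K$ is MCM at $(x,y)$ for all $y$. Call $x\in M_I$ *good* if every $\mathcal K_b$ is MCM at $(x,y)$ for all $y$.

**Lemma 3.7.** *If $x\in M_I$ is good and $\pi_i(x')=\pi_i(x)$, then $x'$ is good.*

*Proof.* Factor $\pi_i$ through
$$\rho:M_I\to\overline M_i=M_i\times_{\mathfrak t/s_i}\mathfrak t.$$
Smooth locally, $\rho$ is a small resolution of the threefold ordinary double point. After the flat base change to $Y$, the target is Gorenstein, $R\rho_*\mathcal O=\mathcal O$ and $\rho^!\mathcal O=\mathcal O$. The fibres are points or projective lines.

Fix $b$ and $y$, and let $\mathcal N$ be the reflexive extension of $\rho_*F_b$. Since $\mathcal K_{ib}$ is MCM at $(x,y)$, Lemma 3.6 shows that the finite pushforward of $\mathcal N$ to $(M_i)_Y$ is MCM at $(\pi_ix,y)$. After shrinking $(M_i)_Y$, we may assume that $\mathcal N$ is MCM.

If $\rho$ is an isomorphism at $x'$, we are done. Otherwise $(x,y)$ and $(x',y)$ lie on one fibre $\ell\cong\mathbb P^1$ of $\rho$.

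The complex $\rho^!\mathcal N=R\mathcal Hom(L\rho^*\mathcal N^\vee,\mathcal O)$ lies in degrees $\ge0$. Its $H^0$ is reflexive and extends $F_b$ by (3.4), so it is $\mathcal K_b$. Moreover,
$$R\rho_*\rho^!\mathcal N=R\mathcal Hom(R\rho_*\mathcal O,\mathcal N)=\mathcal N.$$
The Leray spectral sequence has only two columns, so it degenerates. It gives $R\rho_*\mathcal K_b=\mathcal N$. By Grothendieck duality,
$$R\rho_*R\mathcal Hom(\mathcal K_b,\mathcal O)=\mathcal N^\vee$$
is a sheaf in degree zero. The same degeneration gives $\rho_*\mathcal Ext^j(\mathcal K_b,\mathcal O)=0$ for all $j>0$.

These Ext sheaves vanish at $(x,y)\in\ell$, because $x$ is good. So their supports are finite over a neighbourhood of $\rho(\ell)$. A sheaf with finite support over the target and zero direct image is zero. Hence $\mathcal K_b$ is MCM along all of $\ell$. ∎

The next lemma is where geometric Satake enters.

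**Lemma 3.8.** *Let $x\in M$ be good, with Higgs field regular at $p$. Then every point of $M_I$ over $x$ is good.*

*Proof.* Restrict to the open part of $M$ where the field is regular at $p$. There $M_I=M\times_{\mathfrak c}\mathfrak t$, and $q$ is finite and flat. For a representation $V$ of $G^\vee$, let $V_p$ be the vector bundle on $Y$ associated with the fibre at $p$ of the universal bundle. It suffices to find, for each $b$, a representation $V$ with
$$q^*q_*\mathcal K_b\cong q^*\mathcal K\otimes V_p^*.\tag{3.5}$$
Both sides are reflexive, so we may assume that $y$ is regular.

*Transition functions.* Put $S=R\otimes_{R^W}S_b$. By (3.4), a divisor chart identifies $q^*q_*F_b\otimes F_\emptyset^{-1}$ with $\varepsilon^*S$. For $b=i_1\cdots i_k$, the projective bundle formula gives
$$S=H_T^*(Z_b),\qquad Z_b=G(O)\times^I\mathbf P_{i_1}\times^I\cdots\times^I\mathbf P_{i_k}/I.$$
Over the regular semisimple part of $\mathfrak t$, the module $S$ is a sum of lines indexed by the $T$-fixed points $\sigma\in Z_b$. Let $z^{\lambda_\sigma}$ be the image of $\sigma$ in $\mathrm{Gr}_G$. By the definition of $F_b$, the line indexed by $\sigma$ is $\mathcal K(x_\sigma,y)\otimes\mathcal K(x,y)^{-1}$. Here $x_\sigma$ is the modification of $x$ by $z^{\lambda_\sigma}$ at the point $\tilde p$ specified by $\varepsilon$.

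It is enough to compute transition functions when $x$ is regular. Take an admissible section $s$ of $x$ that is regular at $p$. As a section of $x_\sigma$, it has divisor $\operatorname{div}s-\lambda_\sigma\tilde p$. The chart given by a section $s^\vee$ of $y$ trivializes our line by the ratio of the two symbols $\langle s,s^\vee\rangle$. By (3.1), replacing $s^\vee$ by $fs^\vee$ multiplies this ratio by
$$\lambda_\sigma(f(\tilde p))^{-1}.\tag{3.6}$$

*The representation.* The variety $Z_b$ is smooth and projective, and its map to $\mathrm{Gr}_G$ is $G(O)$-equivariant. By the decomposition theorem, the direct image of the constant sheaf is a sum of shifted Satake sheaves. Let $V$ be the corresponding representation of $G^\vee$.

We use the following result of Ginzburg, in the equivariant form of Yun–Zhu [YZ, Lemma 2.2, Propositions 5.6 and 5.7]. The $T$-equivariant cohomology of the Satake sheaf of $V$ is $V\otimes R$. At $h\in\mathfrak t$, a nonzero multiple of the equivariant Chern class of the determinant bundle acts on it as $e+\iota h$. Here $e$ is a sum of nonzero simple root vectors of $\mathfrak g^\vee$, and the class restricts to $\langle\lambda,\iota h\rangle$ at $z^\lambda$.

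Thus $S\cong V\otimes R$. For general $h$, the lines with $\lambda_\sigma=\lambda$ span the eigenspace of $e+\iota h$ with eigenvalue $\langle\lambda,\iota h\rangle$. The centralizer of $e+\iota h$ is the regular centralizer of $G^\vee$, pulled back to $\mathfrak t$. It acts on this eigenspace through the character $\lambda$.

The Poincaré pairing on $S$ is perfect over $R$, and is diagonal with respect to the fixed points. It therefore gives $S\cong V^*\otimes R$, where the centralizer now acts on the line $\sigma$ through $\lambda_\sigma^{-1}$.

The section $s^\vee$ identifies the fibre of $y$ at $p$ with the Kostant element, which is conjugate over $\mathfrak t$ to $e+\iota h$. Hence (3.6) gives exactly the transition functions of $V_p^*$. This proves (3.5). ∎

*Proof of Proposition 3.2.* We show that every $x\in M$ is good, by induction on the number of points at which its Higgs field is not regular. If there are none, $\mathcal K$ is a line bundle near $\{x\}\times Y$.

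Otherwise let $p$ be such a point. Let $\gamma\in\mathfrak g(O_p)$ represent the field, and choose a lift $\tilde x\in M_I$ of $x$. The element $\gamma$ is $G(K)$-conjugate to its Kostant representative, and its centralizer surjects onto $\pi_1G$. So its affine Springer fibre has a regular point in the neutral component of $\mathrm{Gr}_G$. This gives a modification $x'$ of $x$ at $p$ that is regular at $p$. By induction and Lemma 3.8, a lift $\tilde x'\in M_I$ of $x'$ is good.

The points $\tilde x$ and $\tilde x'$ give two chambers of the affine building whose Iwahori subalgebras contain $\gamma$. Join them by a minimal gallery in an apartment. An affine root that is positive on both end chambers is positive on the whole gallery. So every Iwahori subalgebra along the gallery contains $\gamma$.

The gallery is thus a chain in $M_I$ whose successive members have the same image under some $\pi_i$. By Lemma 3.7, $\tilde x$ is good. By Lemma 3.6 with $\pi=q$, so is $x$. ∎

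## 4. Dolbeault Category of $G$ vs. Dolbeault Category of $G^\vee$

We return to the wild Hitchin spaces $M$ and $Y$. For $x\in M_a$, let $\mathcal K_x$ be the restriction of $\mathcal K$ to $\{x\}\times Y_a$.

### 4.1. Sheaves on Hitchin Fibres

Let $\overline X_a$ be the smooth completion of $\widetilde X_a^\circ$. For $v\in P_a$, the bundle $\mathcal T_v$ extends naturally to $\overline X_a$. On the neutral component this gives a homomorphism
$$\beta:P_a^0\to\operatorname{Jac}(\overline X_a)\otimes X_*(T).$$
Its differential maps $H^1(\operatorname{Lie}J_a)$ onto $H^1(\overline X_a,\mathfrak t\otimes\mathcal O)^W$, with kernel of dimension $\delta_a$.

**Lemma 4.1.** *Fix $x\in M_a$. Let $Z\subset M_a$ be irreducible and locally closed, and suppose that $R\mathrm{Hom}_Y(\mathcal K_{x'},\mathcal K_x)\ne0$ for all $x'\in Z$. Then $\dim Z\le\delta_a$. If equality holds, $Z$ meets $M^{\rm reg}$.*

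*Proof.* Let $x'\in Z$. The fibre $Y_a$ is cut out in $Y$ by a regular sequence, so some $U=\operatorname{Ext}^j_{Y_a}(\mathcal K_{x'},\mathcal K_x)$ is nonzero.

Let $\mathcal L$ be the line bundle $\mathcal K_x\otimes\mathcal K_{x'}^{-1}$ on $P_a^\vee$. Translating by $P_a^\vee$ and using (3.3) gives $U\otimes\mathcal O\cong U\otimes\mathcal L$. Taking determinants shows that $\mathcal L$ is torsion. By (3.2), $\mathcal T_{x'}-\mathcal T_x$ is torsion in $\operatorname{Pic}(\widetilde X_a^\circ)\otimes X_*(T)$.

Choose a variety $Z'\to P_a^0$ of dimension $n-\delta_a$ on which $\beta$ is quasi-finite. Only countably many points of $\operatorname{Jac}(\overline X_a)$ become torsion on $\widetilde X_a^\circ$. Since $\mathcal T_{v+x'}=\mathcal T_v+\mathcal T_{x'}$, the action map $Z'\times Z\to M_a$ has countable, hence finite, fibres. So $\dim Z\le\delta_a$.

In the case of equality, the image has dimension $n$, so it meets $M^{\rm reg}$. Since $M^{\rm reg}$ is $P$-invariant, $Z$ meets it too. ∎

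**Lemma 4.2.** *Only finitely many $v\in P_a$ satisfy $H^0(Y_a,\mathcal K_v)\ne0$.*

*Proof.* The map $v\mapsto\mathcal K_v$ is a homomorphism and $\pi_0(P_a)$ is finite. So $\mathcal K_v$ is numerically trivial. On each irreducible component of the proper reduced stack $Y_a$, a section of $\mathcal K_v$ is therefore either zero or nowhere zero. Hence a nonzero section trivializes $\mathcal K_v$ on some connected component $Y_a'$. It suffices to show that the differential
$$\operatorname{Lie}P_a\to H^1(Y_a',\mathcal O)\tag{4.1}$$
is injective for each such component.

The fibres of $Y$ are reduced. So after passing to a connected étale neighbourhood of $a$, the component $Y'_a$ extends to an open and closed substack $Y'\subset Y$ with connected fibres.

The map $\iota$ identifies $\operatorname{Lie}J$ with $\operatorname{Lie}J^\vee$, and hence $\operatorname{Lie}P$ with $\operatorname{Lie}P^\vee$. Also $\omega_{Y/\mathcal A}$ is the pullback of $(\det\operatorname{Lie}P^\vee)^{-1}$. Cup product and trace give a composite
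$$\det\operatorname{Lie}P^\vee\cong\det\operatorname{Lie}P\to R^n\mathsf h^\vee_*\mathcal O_{Y'}\to\det\operatorname{Lie}P^\vee,$$
which is a regular function $d$ on the base.

Consider a point where $\delta=0$. By Proposition 3.1, the map (4.1) is the differential of an isogeny. The map $\iota$ is rational, so by means of $\beta$ it induces a quasi-isogeny. Thus $d$ is, up to normalization of the trace, the determinant of the differential of a quasi-isogeny from an abelian variety to its dual. Comparing covolumes of the period lattices shows that $|d|^2$ is its degree, up to a positive rational factor and a universal constant.

So on a dense open set, $|d|$ takes only countably many values, all nonzero. Hence $d$ is a nonzero constant. The top exterior power of (4.1) is then nonzero at $a$, and (4.1) is injective. ∎

### 4.2. The Equivalence

**Theorem 4.3.** *The integral transform $\Phi:D^b\mathrm{Coh}(M)\to D^b\mathrm{Coh}(Y)$ with kernel $\mathcal K$ is an equivalence, and $\Phi(\kappa_*\mathcal O_{\mathcal A})=\mathcal O_Y$. The restriction of $\mathcal K$ to $M_a\times Y_a$ gives an equivalence for every $a\in\mathcal A$.*

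*Proof.* Since $\mathcal K$ is MCM, the right adjoint $\Phi^R$ has kernel $\mathcal K^\vee[n]$, up to a line bundle from $\mathcal A$. Let $\Psi\in D^b\mathrm{Coh}(M\times M)$ be the kernel of $\Phi^R\Phi$, and let $\eta:\Delta_*\mathcal O_M\to\Psi$ be the unit.

**Step 1: $\Psi$ is a Cohen–Macaulay sheaf.** By flatness of $\mathcal K$, the derived fibre of $\Psi$ at $(x,x')$ is
$$R\mathrm{Hom}_Y(\mathcal K_{x'},\mathcal K_x)[2n].$$
By Serre duality it lies in degrees $[-2n,0]$. So $\Psi$ is locally a complex of vector bundles in these degrees. Its support lies in $M\times_{\mathcal A}M$. By Proposition 2.5(3) and Lemma 4.1, the part of the support over $\{\delta_a=\delta\}$ has dimension at most
$$(n-\delta)+n+\delta=2n.\tag{4.2}$$
Thus the support has codimension at least $2n$. By the acyclicity lemma, $\Psi$ is a Cohen–Macaulay sheaf in degree zero, with support of pure dimension $2n$.

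Top cohomology commutes with base change, and $\omega_Y$ is trivial on the fibres. So Serre duality gives
$$\operatorname{supp}\Psi=\{(x,x'):\operatorname{Hom}(\mathcal K_x,\mathcal K_{x'})\ne0\}.\tag{4.3}$$

**Step 2: the support is the diagonal.** Let $C$ be a component of the support, and let $\delta$ be the generic value of $\delta_a$ on it. All three bounds in (4.2) are attained on $C$. So a general point $x$ of its first projection is regular, and the fibre of $C$ over $x$ has dimension $\delta$. By Lemma 4.1, this fibre contains a $\delta$-dimensional family of regular points $x'=v+x$.

By (4.3) and multiplicativity, these $v$ satisfy $H^0(Y_a,\mathcal K_v)\ne0$. Lemma 4.2 forces $\delta=0$. Proposition 3.1 then shows that $C$ lies in the image of the diagonal, and that $\eta$ is generically an isomorphism.

**Step 3: $\eta$ is an isomorphism.** Étale locally near a point $x$, write $M=[U/\operatorname{Aut}x]$ with $U$ smooth. On $U\times U$, both $\Delta_*\mathcal O_M$ and $\Psi$ are Cohen–Macaulay of dimension $2n$, with support finite over the first factor. Their direct images are vector bundles of the same rank on $U$. Since $M\setminus M^{\rm reg}$ has codimension at least two, it is enough to show that $\det\eta$ is nonzero at regular points.

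Let $x$ be regular. The fibre of $\eta$ at $x$ is the unit map of $\bigoplus_\nu\mathcal O_x\otimes\nu$, where $\nu$ runs over the characters of the abelian group $\operatorname{Aut}x$. Each summand is simple. Its unit map is therefore injective as soon as $\Phi(\mathcal O_x\otimes\nu)\neq0$.

The finite group $\operatorname{Aut}x$ acts trivially on $\operatorname{Lie}P_a$ and on $T_a\mathcal A$, so it acts trivially on $U$ near $x$. Hence $\mathcal K$ splits over $U$ into isotypic summands, each with support proper over $U$. Every character occurs at a general point, by Proposition 3.1. So every character occurs at $x$. This proves that $\eta$ is an isomorphism, and $\Phi$ is fully faithful.

**Step 4: conclusion.** The hypotheses are symmetric in $M$ and $Y$. Exchanging them shows that the kernel of $\Phi\Phi^R$ is $\Delta_*\mathcal O_Y$, up to a line bundle from $\mathcal A$. So $\Phi^R$ is conservative, and $\Phi$ is an equivalence.

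Both $\mathcal K$ and $\mathcal K^\vee$ are flat over each factor. Their convolutions over $\mathcal A$ therefore commute with restriction to a fibre, and the restricted transforms preserve bounded coherent complexes. This gives the equivalence on each fibre. Finally, $\mathcal K$ is trivial on $\kappa\times_{\mathcal A}Y$ by multiplicativity, so $\Phi(\kappa_*\mathcal O_{\mathcal A})=\mathcal O_Y$. ∎
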